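\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\p{\partial}
\def\bp{\bar{\partial}}
\def\ep{\epsilon}
\def\cH{\mathcal{H}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\sK{\mathsf{K}}
\def\sfp{\mathsf{p}}
\def\bfk{\mathbf{k}}
\def\bfq{\mathbf{q}}
\def\bfp{\mathbf{p}}
\def\Tr{\operatorname{Tr}}
\def\Res{\operatorname{Res}}
\def\Aut{\operatorname{Aut}}
\def\can{\mathrm{can}}
\def\Mbar{\overline{\mathcal{M}}}

\begin{document}

\title{Kodaira-Spencer gravity and higher-genus mirror symmetry for Landau-Ginzburg models}
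\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Feynman graph integrals of Kodaira-Spencer gravity are expected to compute Gromov-Witten invariants of all genera. In this paper, we define these integrals for a Calabi-Yau manifold of any dimension equipped with a superpotential having finitely many critical points, and we prove that they equal the Saito-Givental potential in every genus. The theorem applies to every local holomorphic solution of the quantum master equation with the expected homogeneity, string and dilaton properties, such as the one recently announced by Li and Wang. Our proof rests on a rigidity theorem for differential invariants of plane curves. It follows that Kodaira-Spencer gravity computes the higher-genus Gromov-Witten invariants of toric Fano manifolds and toric Calabi-Yau threefolds, as well as FJRW invariants of invertible polynomials.
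\end{abstract}

\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the enumerative invariants of one space can be computed from the complex geometry of another. In genus zero, the complex side is a theory of period integrals. In higher genus, Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} proposed a holomorphic quantum field theory, Kodaira-Spencer gravity, whose $g$-loop amplitudes should be the genus $g$ Gromov-Witten invariants of the mirror. Costello and Li \cite{CL12} formulated this theory mathematically, in all dimensions and with descendant fields.

The amplitudes on a Calabi-Yau manifold $X$ are sums of the form
\begin{equation}\label{intro sum}
\sum_{\Gamma}\frac{1}{|\Aut(\Gamma)|}\int_{X^{|\Gamma_0|}}\Big(\bigotimes_{v\in\Gamma_0}I_v\Big)\Big(\bigotimes_{e\in\Gamma_1}P\otimes a_1\otimes\cdots\otimes a_n\Big),
\end{equation}
where $\Gamma$ is a graph, the vertices $I_v$ are polydifferential operators, $P$ is a singular kernel, and the $a_i$ are polyvector fields. Three problems stand between \eqref{intro sum} and a mirror theorem:
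\begin{enumerate}[(1)]
\item Prove that the integrals converge.
\item Find vertices that solve the quantum master equation.
\item Evaluate the sums and compare them with the enumerative invariants.
\end{enumerate}

The first problem was solved by Wang \cite{Wang} on affine space and by Wang and Yan \cite{WY} on closed real-analytic K\"ahler manifolds. The second was treated on elliptic curves and on odd-dimensional affine spaces in \cite{CL12,CL15,Li23}. Li and Wang \cite{LW} have recently announced an explicit solution in all dimensions. To our knowledge, the third problem has been solved in all genera only in the following case.

\begin{theorem*}[Li \cite{Li11,Li23}]
The correlators of Kodaira-Spencer gravity on an elliptic curve agree with the Gromov-Witten invariants of the mirror elliptic curve.
\end{theorem*}

That theorem relies on the boson-fermion correspondence, which is special to dimension one. In this paper, we solve the third problem in every dimension for Landau-Ginzburg models. These are triples $(X,\Omega,f)$ consisting of a complex manifold, a holomorphic volume form, and a holomorphic function with finitely many critical points. They arise as the mirrors of toric varieties and of singularities.

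\subsection*{Main results}

A Landau-Ginzburg model has a Brieskorn lattice $H_f$. Once a polarization $L$ is chosen, Givental's formula \cite{Giv01,Giv03} produces a higher-genus potential $\cG^{f,L}$ on $H_f$ from stationary phase expansions and intersection numbers on $\Mbar_{g,n}$. This Saito-Givental potential is commonly taken as the definition of the higher-genus Landau-Ginzburg B-model. Li, Li and Saito \cite{LLS} related its genus-zero part to Kodaira-Spencer theory; for recent work in genus one, see \cite{TY}.

We call a local solution of the quantum master equation \emph{admissible} if it has the expected weights, has bounded order in each genus, and satisfies the string and dilaton equations; see Definition \ref{def admissible}.

\begin{thm}[Theorem \ref{main theorem}]\label{intro main}
Fix an admissible quantization of Kodaira-Spencer gravity in dimension $d\geq1$. For every $d$-dimensional Landau-Ginzburg model $(X,\Omega,f)$ and every polarization $L$, the Feynman graph integrals in the background $f$ converge and define a potential $\cF^{f,L}$ on $H_f$. In all genera and with all descendants,
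\[
\cF^{f,L}=\cG^{f,L}.
\]
\end{thm}

In particular, the answer does not depend on the quantization. We do not construct quantizations here. In Proposition \ref{LW admissible}, we check that the solution of Li and Wang is admissible. Their note outlines its proofs and defers the details to a later paper. We use it only to supply this example, and no other proof below depends on it.

Together with known results on the A-model, Theorem \ref{intro main} gives the following mirror theorems.

\begin{thm}[Corollaries \ref{cor Fano}, \ref{cor FJRW} and \ref{cor threefold}]\label{intro mirror}
For every admissible quantization, the Feynman graph integrals of Kodaira-Spencer gravity compute:
\begin{enumerate}[(1)]
\item on $(\C^*)^d$, the ancestor Gromov-Witten invariants of all genera of every smooth toric Fano $d$-fold;
\item on $\C^d$, the FJRW invariants of all genera of every invertible polynomial in $d$ variables with no chain variable of weight $1/2$;
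\item on the threefolds $uv=\Xi(x,y)$, the Eynard-Orantin free energies of the curve $\Xi=0$ for $g\geq2$, and hence the corresponding Gromov-Witten potentials of smooth semi-projective toric Calabi-Yau threefolds.
\end{enumerate}
\end{thm}

Our proof does not evaluate any loop integral. We first show that the integrals localize at the critical points, and that they are flat for the Gauss-Manin connection. This reduces them to Givental's formula with unknown universal numbers in place of the intersection numbers. We then let two critical points collide. The Feynman graph integrals remain bounded, because the field theory is defined equally well at a degenerate critical point. We prove in Theorem \ref{rigidity} that this boundedness determines the universal numbers.

Several ingredients come from earlier work. The link between Kodaira-Spencer gravity and Givental's formalism is due to Costello and Li \cite{CL12} and, in a finite-dimensional setting, to Shadrin \cite{Sh}. We introduce $f$ through the ancestor-descendant transformation of \cite{Giv01}; the same substitution is used in \cite{LW} for a background vector field. The idea that cancellation of poles along the caustic constrains intersection theory on $\Mbar_{g,n}$ comes from Pandharipande-Pixton-Zvonkine \cite{PPZ} and Janda \cite{Ja}. The $SL_2$-symmetry in Theorem \ref{rigidity} is a local counterpart of the symplectic invariance studied in \cite{EO07}. Part (3) of Theorem \ref{intro mirror} was predicted on physical grounds in \cite{ADKMV,DV}.

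Our method requires a finite critical set. It does not settle the mirror conjecture for compact Calabi-Yau threefolds.

\section{Feynman graph integrals and the Saito-Givental potential}\label{sec setup}

In this section, we fix our conventions for Feynman weights and define admissible quantizations. We then recall the Saito-Givental potential and state the main theorem.

\subsection{Fields and Feynman weights}

Fix a flat complex torus $M$ of dimension $d$, with volume form $dz_1\wedge\cdots\wedge dz_d$. For an open set $U\subset M$, let
\[
A=A(U)=C^\infty(U)[\theta_1,\dots,\theta_d,d\bar z_1,\dots,d\bar z_d]
\]
be the algebra of polyvector fields, and let $A_c$ be the compactly supported ones. We write $A^{i,j}$ for the part of degree $i$ in $\theta$ and $j$ in $d\bar z$. The fields are series in a variable $t$ with coefficients in $A$, and
\[
Q=\bp-t\p,\qquad \p=\sum_{a}\p_{z_a}\p_{\theta_a}.
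\]
An element of $t^kA^{i,j}$ has \textbf{degree} $j-i$ and \textbf{weight} $k+i-1$. The trace $\Tr:A_c\to\C$ is a nonzero constant times the integral of the coefficient in $A^{d,d}$. The constant is fixed in \S\ref{subsec statement}. Formulas are written for even elements and extended by the Koszul rule.

A closed subset of $U^n$ is called proper if all its projections to $U$ are proper maps.

\begin{defn}
A \textbf{kernel} is a series $S=\sum_{k,l\geq0}S_{kl}t_1^kt_2^l$ whose coefficients are distributional polyvector fields on $U\times U$ with proper support. It is smooth if all its coefficients are smooth.

A \textbf{functional} is a series $F=\sum_{g\geq0}\hbar^gF_g$ with $F_g(a)=\sum_{n\geq1}F_{g,n}(a,\dots,a)/n!$, where each $F_{g,n}$ is a symmetric multilinear form on $A_c[t]$ given by properly supported distributions. It is \textbf{stable} if $F_{0,1}=F_{0,2}=0$. It is \textbf{tame} if there are constants $N_g$, with $N_0=-3$, such that
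\[
F_{g,n}(t^{k_1}\alpha_1,\dots,t^{k_n}\alpha_n)=0\quad\text{whenever}\quad\sum_i(k_i-1)>N_g.
\]
\end{defn}

Constant terms are discarded throughout the paper. By properness, $F_{g,n}$ is defined as soon as one of its arguments has compact support. A tame functional is stable and extends to power series in $t$.

Let $F$ be stable, and let $S$ be a smooth symmetric kernel of degree $0$. Write $\p_S$ for one half of the contraction of two derivatives with $S$, and set
\[
W(S,F)=\hbar\log\big(e^{\hbar\p_S}e^{F/\hbar}\big).
\]
This is the usual sum over connected stable graphs with at least one leg, with $S$ on the edges and $F_{g_v,n_v}$ at the vertices. A graph of genus $g$ with $n$ legs has at most $3g-3+n$ edges, and its vertices are confined to a compact set. Hence each coefficient is a finite sum of well-defined terms, provided that $S$ is polynomial in $t_1,t_2$ or that $F$ is tame. We have
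\[
W(S',W(S,F))=W(S+S',F).
\]
If $S_\ep\to S$ smoothly and $F_\ep\to F$ as distributions, with uniform supports and uniform bounds in $t$, then $W(S_\ep,F_\ep)\to W(S,F)$.

If $F$ is tame, so is $W(S,F)$, with constants independent of $S$. Indeed, a graph $\Gamma$ contributes only if
\[
\sum_i(k_i-1)\leq\sum_vN_{g_v}+2|\Gamma_1|=\sum_v(N_{g_v}+2)+2b_1(\Gamma)-2.
\]
Since $N_0+2=-1$, the right-hand side is bounded above in terms of the genus, and is at most $-3$ in genus zero.

\subsection{Admissible quantizations}

For $\bfk=(k_1,\dots,k_n)$, write
\[
\langle\tau_\bfk\rangle_g=\int_{\Mbar_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}.
\]
The classical interaction of \cite{CL12} is
\begin{equation}\label{classical}
I_{0,n}(t^{k_1}\alpha_1,\dots,t^{k_n}\alpha_n)=\langle\tau_\bfk\rangle_0\Tr(\alpha_1\cdots\alpha_n),\qquad n\geq3.
\end{equation}
Let $\mathsf H_r$ be the heat kernel on $M$. With the signs of \cite{CL12}, the propagator and the BV operator are
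\[
P^M_\ep=\int_\ep^1(\bp^*\p\otimes1)\mathsf H_r\,dr,\qquad \Delta_r=\p_{(\p\otimes1)\mathsf H_r}.
\]
The kernel $P^M_\ep$ is independent of $t_1,t_2$. It has degree $0$ and weight $d-3$.

A holomorphic Lagrangian density is a polydifferential operator that involves only the derivatives $\p_{z_a}$, has holomorphic coefficients, and is linear over the forms $d\bar z_a$. Since $\p$ can be absorbed into the vertices, \cite[Theorems 1.1 and 1.2]{WY} give the following result; see also \cite{Wang}.

\begin{thm}[Wang-Yan]\label{WY theorem}
Let $I$ be a stable functional on $M$ whose coefficients are integrals of holomorphic Lagrangian densities. Then every coefficient of $W(P^M_\ep,I)$ converges as a distribution when $\ep\to0$. We denote the limit by $F^M$.
\end{thm}

\begin{defn}\label{def admissible}
An \textbf{admissible quantization} is a stable functional $I$ on $M$, with genus-zero part \eqref{classical}, such that:
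\begin{enumerate}[(1)]
\item The coefficients of $I_g$ are integrals of holomorphic Lagrangian densities with constant coefficients. Each term has at most $m_g$ derivatives in total, where $m_g$ depends only on $g$.
\item $I_{g,n}$ vanishes unless its arguments have total degree $0$ and total weight $(3-d)(g-1)$.
\item For $g,n\geq1$, the string and dilaton equations hold:
\begin{align*}
I_{g,n+1}(1,a_1,\dots,a_n)&=\sum_iI_{g,n}(a_1,\dots,[a_i/t]_+,\dots,a_n),\\
I_{g,n+1}(t,a_1,\dots,a_n)&=(2g-2+n)I_{g,n}(a_1,\dots,a_n).
\end{align*}
Here $[\,\cdot\,]_+$ keeps the nonnegative powers of $t$.
\item The quantum master equation $(Q+\hbar\Delta_1)e^{F^M/\hbar}=0$ holds.
\end{enumerate}
\end{defn}

If $\Tr$ is multiplied by a constant $c$, the kernels are divided by $c$, and $\sum\hbar^gc^{1-g}I_g$ is admissible for the new trace. So the normalization of $\Tr$ imposes no restriction.

The interaction of Li and Wang \cite{LW} is obtained from \eqref{classical} by replacing $\langle\tau_\bfk\rangle_0$ with the differential operator whose symbol is
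\[
V_{g,\bfk}(\bfp)=\int_{\mathcal M_{g,n}}\frac{\Theta_g(\bfp)^{dg}}{(dg)!}\prod_i\psi_i^{k_i},\qquad \sum_ik_i=(3-d)g+n-3.
\]
Here $\bfp=(p_1,\dots,p_n)\in(\C^d)^n$, $\sum p_i=0$, and $p_i$ stands for the holomorphic derivative of $\alpha_i$. The $\psi_i$ are smooth Chern forms on $\Mbar_{g,n}$. The closed $(1,1)$-form $\Theta_g(\bfp)$ is quadratic in $\bfp$. For integral $\bfp$, it is the pullback of the canonical theta form under the Abel-Jacobi map of the $d$ divisors defined by $\bfp$. Li and Wang state the following:
\begin{enumerate}[(a)]
\item $\Theta_g(\bfp)$ extends smoothly to a compact real resolution of $\Mbar_{g,n}$, and $V_{g,\bfk}$ is a homogeneous polynomial of degree $2dg$ \cite[Lemmas 1.4 and 1.6]{LW}.
\item The quantum master equation holds on $\C^d$ and on $M$ \cite[Theorems 1.11 and 2.1]{LW}.
\end{enumerate}

\begin{prop}\label{LW admissible}
Statements (a) and (b) imply that the Li-Wang interaction is admissible.
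\end{prop}

\begin{proof}
Only condition (3) needs an argument, and we may take $\bfp$ real. The theta form is semipositive, so $\Theta_g(\bfp)$ is semipositive for integral $\bfp$. By homogeneity and continuity, the same holds for real $\bfp$. By (a), the form $\Theta_g(\bfp)^{dg}$ has finite mass. By the Skoda-El Mir theorem \cite[Chapter III, \S2]{Dem}, its extension by zero is a closed current on $\Mbar_{g,n}$. Its integral against a smooth closed form therefore depends only on the cohomology class of that form.

Let $\pi:\Mbar_{g,n+1}\to\Mbar_{g,n}$ be the forgetful map, with sections $D_i$. Then $\Theta_g(\bfp,0)=\pi^*\Theta_g(\bfp)$. On $\Mbar_{g,n+1}$, represent $\psi_i$ by $\pi^*\psi_i+\vartheta_i$, where $\vartheta_i$ is a Thom form supported near $D_i$. Since $\pi$ is a submersion near $D_i$, the fiber integral of $\prod_{i\leq n}\psi_i^{k_i}$ is a smooth closed form on $\Mbar_{g,n}$. Its class is $\sum_i\psi_i^{k_i-1}\prod_{j\neq i}\psi_j^{k_j}$, which gives the string equation.

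The class $\psi_{n+1}$ vanishes on each $D_i$, so it has a representative vanishing on the supports of the $\vartheta_i$. Over $\mathcal M_{g,n}$, the fiber integral of $\psi_{n+1}\prod_{i\leq n}\psi_i^{k_i}$ is then exactly $(2g-2+n)\prod\psi_i^{k_i}$. This gives the dilaton equation.
\end{proof}

\subsection{The Saito-Givental potential}\label{subsec SG}

Let $(X,\Omega,f)$ be a $d$-dimensional Landau-Ginzburg model with critical set $Z$. We allow $f$ to be multivalued if $df$ is single-valued. The \textbf{Brieskorn lattice} is the free $\C[[t]]$-module
\[
H_f=\bigoplus_{p\in Z}H_{f,p},\qquad H_{f,p}=\Omega^d_{X,p}[[t]]\big/(df\wedge{}-t\,d)\,\Omega^{d-1}_{X,p}[[t]].
\]
We write $[\phi]$ for the class of $\phi\,\Omega$. At a Morse critical point $p$, the stationary phase expansion
\[
\sigma_p([\phi])\sim(2\pi t)^{-d/2}\int e^{-(f-f(p))/t}\phi\,\Omega
\]
is an isomorphism $H_{f,p}\to\C[[t]]$. Its sign depends on a square root of the Hessian determinant. Put
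\[
e_p=\sigma_p^{-1}(1),\qquad q_p=\sigma_p([-t])\in t\,\C[[t]].
\]

Let $\sK$ be the higher residue pairing \cite{KS}. It is nondegenerate, and we normalize it so that for Morse $f$ one has \cite{Pham}
\begin{equation}\label{Pham}
\sK(a,b)=\sum_p\sigma_p(a)(-t)\,\sigma_p(b)(t).
\end{equation}
The form $\omega=\Res_{t=0}\sK\,dt$ is symplectic on $H_f[t^{-1}]$. A \textbf{polarization} is an isotropic complement $L$ of $H_f$. The map $v\mapsto\omega(v,\cdot)$ identifies $L$ with the continuous dual of $H_f$, and we write $\iota_v$ for the corresponding contraction. Symmetric tensors $C\in H_f\widehat\otimes H_f$ act simply transitively on polarizations by
\[
L+C=\{v+\iota_vC:v\in L\}.
\]
A Morse function has the canonical polarization $L_\can=\bigoplus_pt^{-1}\C[t^{-1}]e_p$.

By a \textbf{holomorphic family} we mean functions $f_s$ on a fixed $(X,\Omega)$, holomorphic in a parameter $s$ in a polydisc $\D$, whose critical sets are finite and lie in one compact set. The lattices $H_{f_s}$ have local holomorphic frames and carry the Gauss-Manin connection
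\[
\nabla=\p_s-\dot f/t,\qquad\dot f=\p_sf_s.
\]
At a Morse critical point with constant critical value, $\nabla e_p=0$. A family of polarizations is holomorphic if the projections onto $H_{f_s}$ have holomorphic matrix coefficients.

For $q=\sum_{l\geq1}q_lt^l$ with $q_1\neq0$, define
\begin{equation}\label{shifted}
\langle\tau_\bfk\rangle_g(q)=\sum_{m\geq0}\frac{(-q_1)^{2-2g-n-m}}{m!}\sum_{l_1,\dots,l_m\geq2}\langle\tau_\bfk\tau_{l_1}\cdots\tau_{l_m}\rangle_g\,q_{l_1}\cdots q_{l_m}.
\end{equation}
The sum is finite for dimension reasons. By the dilaton equation, $\p/\p q_l$ inserts $\tau_l$ for every $l\geq1$.

\begin{defn}\label{def Givental}
Let $f$ be Morse. The \textbf{Saito-Givental potential} is defined by
\[
\cG^{f,L_\can}_{g,n}(t^{k_1}e_p,\dots,t^{k_n}e_p)=\langle\tau_\bfk\rangle_g(q_p),\qquad\cG^{f,L_\can+C}=W(C,\cG^{f,L_\can}),
\]
where $\cG^{f,L_\can}_{g,n}$ vanishes on arguments from different critical points.
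\end{defn}

Suppose that $L=\bigoplus_at^{-1}\C[t^{-1}]\phi_a$ for a $\sK$-orthonormal basis $\phi_a$. Then
\[
C=\frac{\sum_pe_p\otimes e_p-\sum_a\phi_a\otimes\phi_a}{t_1+t_2},
\]
and Definition \ref{def Givental} is Givental's formula for the ancestor potential \cite{Giv01,Giv03}. The columns of the $R$-matrix are the $e_p$, and the dilaton shift is $[-t]$.

We recall Milanov's theorem \cite[Theorem 1.1]{Mil}: for an isolated singularity and any primitive form, the coefficients of the ancestor potential extend holomorphically to the whole base of the miniversal deformation. We need it for an arbitrary volume form. The passage to that case uses the rationality of the potential in the dilaton shift, as in \cite{CI}.

\begin{prop}\label{Milanov}
Let $f_s$ be a holomorphic family that is Morse for generic $s$. Every polarization $L$ for $f_0$ extends locally to a holomorphic family $L_s$. The coefficients of $\cG^{f_s,L_s}$ in a holomorphic frame extend holomorphically over $s=0$, and their value there depends only on $(X,\Omega,f_0,L)$.
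\end{prop}

\begin{proof}
Near each critical point of $f_0$, the family is induced from a miniversal deformation. Choose a primitive form $\zeta$ on it, which exists by \cite{MS}. Its opposite subspaces give a holomorphic family of polarizations. Any other holomorphic family differs from this one by a holomorphic tensor $C_s$, whose value at $0$ is arbitrary. The operation $W(C_s,-)$ preserves holomorphicity. So it suffices to treat a miniversal deformation with this polarization.

Replace $[-t]$ in Definition \ref{def Givental} by a variable $\bfq\in tH_{f_s}$. Let $\Delta(\bfq,s)$ be the determinant of multiplication by $\bfq/(-t\zeta)$ on the Jacobian ring. By \eqref{shifted}, each coefficient of the potential has the form $N(\bfq,s)/\Delta(\bfq,s)^m$. Here $N$ is a polynomial of bounded degree in finitely many coordinates of $\bfq$, defined when $f_s$ is Morse.

The Taylor coefficients of $N/\Delta^m$ at $\bfq=-t\zeta$ are ancestor correlators, so they extend holomorphically by Milanov's theorem. Hence so do the coefficients of $N$. Since $\Omega$ vanishes nowhere, $\Delta([-t],s)\neq0$. This proves the extension.

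Finally, two families $f_s$ and $f'_{s'}$ through $f_0$ are contained in the single family $f_s+f'_{s'}-f_0$, so they give the same value.
\end{proof}

This value defines $\cG^{f,L}$ for every $f$. If $[1]$ is the value of a primitive form and $L$ is its opposite subspace, the proof shows that $\cG^{f,L}$ is the usual ancestor potential of the singularity.

\subsection{Statement of the main theorem}\label{subsec statement}

Near each critical point, choose coordinates in which $\Omega=dz_1\wedge\cdots\wedge dz_d$. After translations, these identify a neighborhood of $Z$ with an open set $U\subset M$. Put
\[
Q_f=e^{f/t}Qe^{-f/t}=Q+\sum_a(\p_{z_a}f)\,\p_{\theta_a}.
\]
By \cite[\S2]{LLS}, the cohomology of $(A_c[[t]],Q_f)$ is $H_f$, and $\Tr(a(-t)b(t))$ induces a universal nonzero multiple of $\sK(a,b)$. We normalize $\Tr$ so that this multiple is $1$.

In \S\ref{sec twist}, we use an admissible quantization $I$ to construct Feynman graph integrals on $U$ in the background $f$. They define a potential $\cF^{f,L}$ on $H_f$; see Definition \ref{def KS}.

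\begin{thm}\label{main theorem}
For every admissible quantization, every $d$-dimensional Landau-Ginzburg model and every polarization $L$,
\[
\cF^{f,L}_{g,n}=\cG^{f,L}_{g,n}\qquad\text{for all }n\geq1,\ 2g-2+n>0.
\]
In particular, $\cF^{f,L}$ is independent of the quantization and of the coordinates.
\end{thm}

The proof is completed in \S\ref{subsec proof}.

\section{Feynman graph integrals with a superpotential}\label{sec twist}

In this section, we construct $\cF^{f,L}$. We regard $f$ as a background field and sum over all its insertions. This changes both the vertices and the propagator. We then correct the propagator by a smooth kernel, so that the graph sum descends to cohomology.

\subsection{Review of Givental's quantization formalism}

Let $\cH$ be $A((t))$ or $A((t^{-1}))$. Write $\cH=\cH_+\oplus\cH_-$ for the decomposition into nonnegative and negative powers of $t$. When one argument has compact support, set
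\[
\omega(a,b)=\Res\Tr(a(-t)b(t))\,dt,
\]
where $\Res$ takes the coefficient of $t^{-1}dt$. All operators below, and their adjoints, have properly supported matrix coefficients that are continuous on smooth sections. The block of $h$ from $\cH_-$ to $\cH_+$ is denoted by $h_{+-}$, and similarly for the other blocks. We call $h$ \textbf{lower triangular} if $h_{+-}=0$.

We regard a functional of $a$ as a function of $\bfq=a-t$. Two kinds of symplectic transformations act on $e^{F/\hbar}$.
\begin{enumerate}[(1)]
\item A symmetric kernel $S$ defines $T_S(a+v)=a-\iota_vS+v$, for $a\in\cH_+$ and $v\in\cH_-$. If $S$ is smooth, we set $\widehat T_S=e^{\hbar\p_S}$.
\item If $B$ is symplectic and lower triangular, then $\widehat B^{-1}$ replaces $F(\bfq)$ by
\begin{equation}\label{lower action}
(B^*F)(\bfq)=F(B_{++}\bfq)-\tfrac12\omega(B_{-+}\bfq,B_{++}\bfq).
\end{equation}
\end{enumerate}
Let $h$ be infinitesimally symplectic, with $h_{+-}v=\iota_vC$ for a smooth kernel $C$. Its quantization is defined by
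\begin{equation}\label{quantization}
\hbar e^{-F/\hbar}\,\widehat h\,e^{F/\hbar}=-dF(h_{++}\bfq)+\tfrac12\omega(h_{-+}\bfq,\bfq)-\hbar\p_CF-\tfrac12C(dF,dF).
\end{equation}
For a connection, we put $\widehat{\p_s+h}=\p_s+\widehat h$. For $D=h$ or $D=\p_s+h$, we say that $D$ \textbf{annihilates} $F$ if $D_{+-}$ has a smooth kernel and $e^{-F/\hbar}\widehat De^{F/\hbar}$ has no nonconstant term.

For both kinds of transformations, one has the standard rule \cite{Giv01}
\begin{equation}\label{conjugation}
\widehat T\,\widehat D\,\widehat T^{-1}=\widehat{TDT^{-1}}+\text{constant}.
\end{equation}
For lower triangular $T$, this is the chain rule. For $T_S$, it holds because conjugation by $e^{\hbar\p_S}$ fixes $v=\hbar\,\p/\p\bfq$ and sends $\bfq$ to $\bfq+\iota_vS$. After constants are removed, \eqref{conjugation} is an identity between sums over connected graphs with at least one leg. In each use below, these sums are finite.

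We need two facts from \cite{CL12}. First, the graph of $dI_0$ is the cone
\begin{equation}\label{cone}
\{\bfq+v:\omega(v,\cdot)=dI_0\}=\{-te^{-\phi/t}:\phi\in A[[t]]\},
\end{equation}
formally in $\phi$. This is the Lagrangian cone of a point with coefficients in $A$. Second, the block $Q_{+-}$ is the operator with kernel $\pm(\p\otimes1)\delta$, and the quantum master equation says that $T_{P^M_0}QT_{P^M_0}^{-1}$ annihilates $F^M$.

\subsection{Twisted vertices and twisted propagators}

A \textbf{cutoff} is a smooth, symmetric, properly supported function $\chi$ on $U\times U$ that equals $1$ near the diagonal. For $\ep\geq0$, put $P_\ep=\chi P^M_\ep$. For $v=v_0(-t)^{-1}+O(t^{-2})$, we have $\iota_vP_\ep=\sfp_\ep v_0$, where
\[
\sfp_\ep:A^{i,j}\longrightarrow A^{i-1,j-1}.
\]
The kernels $P^M_\ep$ are translation invariant. They converge as distributions, and smoothly away from the diagonal. Hence $\sfp_\ep\to\sfp_0$ as operators on smooth sections.

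\begin{lem}\label{cutoff}
The limit $F=\lim_{\ep\to0}W(P_\ep,I)$ exists on $U$ and is annihilated by $T_{P_0}QT_{P_0}^{-1}$. Its genus $g$ part has weight $(3-d)(g-1)$. The kernels of $\sfp_\ep^2$ converge smoothly.
\end{lem}

\begin{proof}
The weight is correct because every edge has weight $d-3$. Suppose first that $U=M$. Then $P_\ep-P^M_\ep$ converges smoothly, so $F=W(P_0-P_0^M,F^M)$ by Theorem \ref{WY theorem}. The equation follows from \eqref{conjugation}. The operator of $P^M_\ep$ has square zero because $\p^2=0$, so every term of $\sfp_\ep^2$ contains the factor $P_\ep-P^M_\ep$. This proves the last assertion.

For general $U$, test an assertion on one coefficient and on one compact set. It then involves only values $\chi(z,w)$ with $z$ or $w$ in some compact subset of $U$. Choose $\beta\in C_c^\infty(U)$ equal to $1$ near this subset, and put $\rho=1-(1-\beta(z))(1-\beta(w))$. Then $\chi\rho+1-\rho$ is a cutoff on $M\times M$ with the same relevant values, and the first case applies.
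\end{proof}

Let $E$ be multiplication by $e^{-f/t}$ on $A((t^{-1}))$. It is symplectic and lower triangular. Define the \textbf{twisted interaction} $I^f=E^*I$. Since $f$ has weight $-1$, each coefficient of $I^f$ is a polynomial in $f$. Since $E$ preserves the cone \eqref{cone},
\[
I^f_0=I_0,\qquad I^f_g(a)=I_g\big(f+[e^{-f/t}a]_+\big)\quad(g\geq1).
\]

\begin{lem}\label{twisted vertices}
The functional $I^f$ is unchanged when a locally constant function is added to $f$. It is tame, with constants independent of $f$, and it satisfies the dilaton equation.
\end{lem}

\begin{proof}
Let $g\geq1$ and $\mu_c=f+c+[e^{-(f+c)/t}a]_+$. Then $\p_c\mu_c=1-[\mu_c/t]_+$. The string equation gives $\p_cI_g(\mu_c)=0$, which proves the first assertion.

Integrate by parts in $I^f_{g,n}(t^{k_1}\alpha_1,\dots,t^{k_n}\alpha_n)$ until $\alpha_1$ carries no derivative. The resulting density is unique. It is a universal polynomial in the jets of $f$ and of the $\alpha_i$, with at most $m_g$ derivatives. By uniqueness and the first assertion, every factor $f$ is differentiated. So there are at most $m_g$ such factors, and the weight condition gives
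\[
\sum_i(k_i-1)\leq m_g+(3-d)(g-1).
\]

Finally, the dilaton equation says that $I_g$ is homogeneous of degree $2-2g$ in $\bfq$. The linear substitution $\bfq\mapsto E_{++}\bfq$ preserves this property.
\end{proof}

Let $P^f_\ep$ be the kernel, independent of $t_1,t_2$, of the operator
\[
\sfp_\ep^f=(1-\sfp_\ep f)^{-1}\sfp_\ep=\sum_{j=0}^{d-1}(\sfp_\ep f)^j\sfp_\ep.
\]

\begin{defn}
A \textbf{propagator} for $f$ is a kernel $\Pi=P_0^f+S$, where $S$ is smooth, symmetric and of degree $0$. We set
\begin{equation}\label{def F Pi}
F[\Pi]=\lim_{\ep\to0}W(P^f_\ep+S,I^f),\qquad Q^\Pi=T_\Pi Q_fT_\Pi^{-1}.
\end{equation}
For a holomorphic family $f_s$ and a smooth family $S_s$, we also set $\nabla^\Pi=T_\Pi\nabla T_\Pi^{-1}$, where the derivative is taken along a real path in $\D$. Both operators act on $A((t))$.
\end{defn}

\begin{prop}\label{twisted theory}
Let $\Pi$ be a propagator.
\begin{enumerate}[(1)]
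\item The limit $F[\Pi]$ exists. It is tame, with constants depending only on $I$, and it satisfies the dilaton equation.
\item The operators $Q^\Pi$ and $\nabla^\Pi$ annihilate $F[\Pi]$.
\item The set of propagators and the map $\Pi\mapsto F[\Pi]$ are independent of $\chi$. They are also unchanged when a locally constant function is added to $f$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the symplectic operator
\[
B_\ep=T_{P_\ep}\,E\,T_{P^f_\ep}^{-1}
\]
on $A((t^{-1}))$. For $v=v_0(-t)^{-1}+O(t^{-2})$, we compute
\[
[B_\ep v]_+=\sfp^f_\ep v_0-\sfp_\ep(v_0+f\sfp^f_\ep v_0)=0.
\]
Thus $B_\ep$ is lower triangular. Its block $b_\ep=(B_\ep)_{++}$ differs from $E_{++}$ by an operator that lowers the Dolbeault degree, so $b_\ep$ is invertible on $A[t]$. Since $\sfp_\ep$ kills functions, $b_\ep(a-t)=f+b_\ep a-t$.

We claim that, for $\ep>0$,
\begin{equation}\label{resummation}
W(P^f_\ep,I^f)=B_\ep^*\,W(P_\ep,I).
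\end{equation}
Replace $f$ by $sf$. By the weight condition, all coefficients of both sides are polynomials in $s$. By \eqref{conjugation}, both sides are annihilated by the connection
\begin{equation}\label{connection identity}
B_\ep^{-1}\p_sB_\ep=T_{P^f_\ep}\nabla T_{P^f_\ep}^{-1}.
\end{equation}
This determines their Taylor series in $s$ from their common value at $s=0$, and proves \eqref{resummation}.

By \eqref{lower action} and Lemma \ref{cutoff}, the right-hand side of \eqref{resummation} converges to $B_0^*F$. By Lemma \ref{twisted vertices}, the left-hand side is tame uniformly in $\ep$ and $f$. Therefore
\[
F[\Pi]=W(S,B_0^*F),
\]
and this functional is tame. Attaching a leg $t$ to a vertex multiplies a graph by $2g_v-2+n_v$, and these numbers add up to $2g-2+n$. A trivalent genus-zero vertex with a leg $t$ vanishes. This proves (1).

For $S=0$, we have $Q^\Pi=B_0^{-1}(T_{P_0}QT_{P_0}^{-1})B_0$. The block $(T_{P_0}QT_{P_0}^{-1})_{+-}$ has a smooth kernel that is polynomial in $t_1,t_2$. The kernel of $Q^\Pi_{+-}$ is its image under $b_0^{-1}\otimes b_0^{-1}$, and is again smooth. Also, $\nabla^\Pi=B_0^{-1}\p_sB_0$ is lower triangular, and $F$ does not depend on $s$. Hence (2) holds for $S=0$, by Lemma \ref{cutoff} and \eqref{conjugation}. Both operators preserve $A[t,t^{-1}]$ and are $t$-adically continuous, so the equations extend to power series by tameness. Conjugation by $T_S$ gives (2) in general.

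If $\chi$ is changed, then $P_\ep$ changes by a smoothly convergent kernel, and so does $P_\ep^f$. This proves the first part of (3). Now let $c$ be locally constant. We may choose $\chi$ to vanish between different components of $U$, so that $c$ commutes with $\sfp_\ep$. Then
\[
\sfp_\ep^{f+c}-\sfp_\ep^f=c\,(1-\sfp_\ep(f+c))^{-1}\,\sfp_\ep^2\,(1-f\sfp_\ep)^{-1}
\]
has a smoothly convergent kernel by Lemma \ref{cutoff}. Since $I^{f+c}=I^f$, the second part follows.
\end{proof}

\subsection{Complete propagators and correlators}

We first compute the relevant cohomology groups.

\begin{lem}\label{cohomology}
With the differential induced by $Q_f$, the following hold.
\begin{enumerate}[(1)]
\item For every open set $V$ with $Z\subset V\subset U$, both $A_c(V)[[t]]$ and $A(V)[[t]]$ have cohomology $H_f$, concentrated in degree $0$.
\item For every open set $V\subset U\times U$, the smooth kernels whose coefficients are supported in $V$ have cohomology
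\[
\bigoplus_{(p,p')\in V\cap(Z\times Z)}H_{f,p}\widehat\otimes H_{f,p'},
\]
concentrated in degree $0$.
\item In a holomorphic family, a holomorphic section of $H_{f_s}$ is represented by a smooth family of compactly supported cocycles. A holomorphic family of closed smooth kernels of degree $1$, with supports uniform in $s$, has a smooth family of primitives.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo $t$, the differential is that of the Dolbeault resolution of the Koszul complex of $\p_{z_1}f,\dots,\p_{z_d}f$. This is a complex of fine sheaves, quasi-isomorphic to the skyscraper sheaf of Jacobian rings. The same holds on $U\times U$ modulo $t_1,t_2$. All the families of supports in the statement are paracompactifying, so the cohomology is the sum of the stalks at the points of $V$. It lies in a single degree. Hence the complete filtration by powers of $t$, or of $(t_1,t_2)$, gives (1) and (2).

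For (3), apply the same argument on $U\times\D$ and $U\times U\times\D$, including the forms $d\bar s$. The skyscraper sheaf is replaced by the structure sheaf of the relative critical locus. This locus is finite over $\D$, hence Stein, so the cohomology again lies in degree $0$ and does not depend on the support condition. Holomorphic families of cocycles are cocycles in this total complex. We choose representatives or primitives there and keep the components without $d\bar s$.
\end{proof}

\begin{lem}\label{graphs on cohomology}
Let $F$ be a tame $Q_f$-closed functional. Consider a connected graph with $F$ at the vertices, closed smooth kernels on the edges, and cocycles on the legs, at least one of which has compact support. Its Feynman weight equals the Feynman weight of the same graph formed from the cohomology classes.
\end{lem}

\begin{proof}
The Feynman weight is a multilinear chain map in the kernels and the legs, so it depends only on their classes. Choose compactly supported cocycles $\phi_a$ representing a basis of $H_f$. By Lemma \ref{cohomology}, we may replace each kernel by a series in the tensors $t^k\phi_a\otimes t^l\phi_b$. For such kernels the assertion is immediate.
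\end{proof}

\begin{defn}
A propagator $\Pi$ is \textbf{complete} if $Q^\Pi_{+-}=0$.
\end{defn}

Since $Q^\Pi_{-+}=0$ always, completeness means that the isotropic subspace $T_\Pi^{-1}\cH_-=\{v+\iota_v\Pi\}$ is a subcomplex of $(A_c((t)),Q_f)$. It is complementary to $A_c[[t]]$. Its cohomology is therefore a polarization, denoted by $L_\Pi$. By Proposition \ref{twisted theory}(2), the functional $F[\Pi]$ is $Q_f$-closed.

\begin{prop}\label{complete}
Every polarization $L$ equals $L_\Pi$ for some complete propagator $\Pi$. The functional $\cF^{f,L}$ on $H_f$ induced by $F[\Pi]$ does not depend on the choice of such a $\Pi$, and
\begin{equation}\label{change of polarization}
\cF^{f,L+C}=W(C,\cF^{f,L}).
\end{equation}
For holomorphic families $f_s$ and $L_s$, one can choose $\Pi$ smoothly in $s$. In particular, the coefficients of $\cF^{f_s,L_s}$ in a holomorphic frame are smooth in $s$.
\end{prop}

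\begin{proof}
Let $K$ be the smooth kernel of $Q^\Pi_{+-}$ for $\Pi=P^f_0$. It has degree $1$, and it is closed because $(Q^\Pi)^2=0$. Adding $S$ to $\Pi$ changes $K$ by $\pm Q_fS$. By Lemma \ref{cohomology}(2), the kernel $K$ has a primitive, which we may symmetrize. So a complete propagator $\Pi$ exists.

The other complete propagators are $\Pi+S$ with $S$ closed. They satisfy
\[
L_{\Pi+S}=L_\Pi+[S],\qquad F[\Pi+S]=W(S,F[\Pi]).
\]
Every symmetric tensor occurs as $[S]$. Lemma \ref{graphs on cohomology} now proves both the independence of $\Pi$ and \eqref{change of polarization}.

In a family, $K$ is holomorphic in $s$, so Lemma \ref{cohomology}(3) gives a smooth family of complete propagators $\Pi_s$. It also gives smooth families of cocycles $\phi_a$ representing a frame. The coefficients of the tensor $L_s-L_{\Pi_s}$ are obtained by pairing smooth families of cocycles, so they are smooth. We add to $\Pi_s$ the corresponding series in $t^k\phi_a\otimes t^l\phi_b$. The last assertion follows because each coefficient of $B_0^*F$ is polynomial in $f_s$.
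\end{proof}

\begin{defn}\label{def KS}
We call $\cF^{f,L}$ the \textbf{Kodaira-Spencer potential}. For $g\geq2$, the \textbf{free energy} is defined by the dilaton equation:
\[
\cF^{f,L}_{g,0}=\frac{1}{2g-2}\cF^{f,L}_{g,1}([t]).
\]
\end{defn}

\subsection{Locality and homogeneity}

\begin{prop}\label{locality}
The potential $\cF^{f,L}$ is unchanged if $U$ is replaced by a smaller neighborhood $U'$ of $Z$. If $L=\bigoplus_pL_p$, then $\cF^{f,L}$ is the sum of the potentials of the germs of $f$ at the points $p\in Z$.
\end{prop}

\begin{proof}
Fix $(g,n)$. Let $Z_r$ be the $r$-neighborhood of $Z$, and choose $r$ with $Z_{4r}\Subset U'$. Let $\delta>0$ be small compared with $r/(3g+n)$, and put
\[
V=\{(z,w):\operatorname{dist}(z,w)<\delta\}\cup(Z_\delta\times Z_\delta).
\]
Choose $\chi$ so that $P^f_\ep$ is supported in the first of these two sets. By Lemma \ref{cohomology}(2), there is a complete propagator $\Pi=P_0^f+S$ with $L_\Pi=L$ and with $S$ supported in $V$.

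On $U'$, choose a cutoff that agrees with $\chi$ when one of the two points lies in $Z_{3r}$. Choose $\beta\in C_c^\infty(U')$ equal to $1$ on $Z_{3r}$. Let $\Pi''$ be the propagator on $U'$ with smooth part $\beta(z)\beta(w)S$. It agrees with $\Pi$ when one point lies in $Z_{2r}$. So the kernel of $Q^{\Pi''}_{+-}$ is supported in $(U'\setminus\overline{Z_r})^2$. This open set misses $Z\times Z$. By Lemma \ref{cohomology}(2), we can correct $\Pi''$ inside it to obtain a complete propagator $\Pi'$ on $U'$.

Now $\Pi'$ and $\Pi$ agree when one point lies in $Z_r$, and so do their regularizations in \eqref{def F Pi}. All cohomology classes of $\cH_+$ and $\cH_-$ have representatives supported in $Z_\delta$. Hence $L_{\Pi'}=L$. With these representatives on the legs, every vertex of a graph of type $(g,n)$ is confined to $Z_r$. The two graph sums therefore agree.

For the last assertion, take $U'$ to be a disjoint union of balls, and take a propagator with no component between different balls.
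\end{proof}

For $\lambda>0$, let $R_\lambda$ multiply elements of weight $w$ by $\lambda^w$. Then $R_\lambda Q_f=Q_{f/\lambda}R_\lambda$.

\begin{lem}\label{scaling}
We have $\cF_g^{f/\lambda,R_\lambda L}(R_\lambda a)=\lambda^{(3-d)(g-1)}\cF_g^{f,L}(a)$.
\end{lem}

\begin{proof}
The same identity holds for $I^f_g$, by the weight condition. The map $\Pi\mapsto\lambda^{3-d}(R_\lambda\otimes R_\lambda)\Pi$ sends $P^f_\ep$ to $P^{f/\lambda}_\ep$. Since $R_\lambda$ multiplies $\omega$ by $\lambda^{d-3}$, this map conjugates $T_\Pi$ by $R_\lambda$. So it preserves completeness and sends $L$ to $R_\lambda L$. A graph $\Gamma$ of genus $g$ is multiplied by $\lambda$ to the power
\[
(3-d)\Big(\sum_v(g_v-1)+|\Gamma_1|\Big)=(3-d)(g-1).\qedhere
\]
\end{proof}

\section{Morse critical points}\label{sec Morse}

In this section, we reduce the Kodaira-Spencer potential of a Morse function to a universal collection of numbers. For $f=\frac12\sum z_a^2$, define
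\[
\langle\tau_\bfk\rangle^I_g=\cF^{f,L_\can}_{g,n}([t^{k_1}],\dots,[t^{k_n}]),\qquad n\geq1,\quad 2g-2+n>0.
\]

\begin{prop}\label{Morse}
The following hold.
\begin{enumerate}[(1)]
\item The numbers $\langle\tau_\bfk\rangle^I_g$ vanish unless $\sum(k_i-1)=3g-3$. They satisfy the string and dilaton equations, and $\langle\tau_0^3\rangle_0^I=1$.
\item For every Morse function $f$, the potential $\cF^{f,L}$ is given by Definition \ref{def Givental}, with $\langle\tau_\bfk\rangle^I_g$ in place of $\langle\tau_\bfk\rangle_g$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{change of polarization} and Proposition \ref{locality}, it suffices to treat one critical point with the polarization $L_\can$. By translation invariance and Proposition \ref{twisted theory}(3), we may assume that this point is $0$ and that $f(0)=0$. We drop the index $p$ and write
\[
c_{g,\bfk}(f)=\cF^{f,L_\can}_{g,n}(t^{k_1}e,\dots,t^{k_n}e).
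\]

\emph{Step 1: the differential equation.} Let $f_s$ be a holomorphic family of Morse germs. Choose a smooth family of complete propagators with polarization $L_\can$. Let $a_s$ be a smooth family of compactly supported cocycles representing $\sum_kx_kt^ke$, where the $x_k$ are formal variables. Since $\nabla^\Pi t=-\dot f$ lies in $\cH_+$, Proposition \ref{twisted theory}(2) and \eqref{quantization} give
\begin{equation}\label{variation}
\frac{d}{ds}F(a_s)=dF\big(\nabla^\Pi_{++}(a_s-t)\big)-\tfrac12\omega(\nabla^\Pi_{-+}a_s,a_s)+\hbar\p_CF+\tfrac12C(dF,dF).
\end{equation}
Here $F=F[\Pi_s]$, and $C$ is the smooth kernel of $\nabla^\Pi_{+-}$.

The operator $\nabla$ commutes with $Q_f$. It is compatible with the trace pairing, which is nondegenerate on cohomology, so it sends smooth families of exact cocycles to exact cocycles. Thus it induces the Gauss-Manin connection. Since $Q^\Pi$ is block diagonal, each block of $\nabla^\Pi$ commutes with the differentials. These blocks induce the blocks of the Gauss-Manin connection for the decomposition $H_f\oplus L_\can$. In particular, $C$ is closed. If the Gauss-Manin connection preserves $L_\can$, then $[C]=0$, and the last two terms of \eqref{variation} vanish by Lemma \ref{graphs on cohomology}.

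Suppose that the critical value is constant. Then $\nabla(t^ke)=0$ for all $k\in\mathbb Z$. Both off-diagonal blocks vanish on cohomology, and $\nabla^\Pi_{++}(a_s-t)$ represents $\nabla[-t]=\dot q\,e$. Hence
\begin{equation}\label{flatness}
\frac{d}{ds}c_{g,\bfk}(f_s)=\sum_{l\geq1}\dot q_l\,c_{g,(\bfk,l)}(f_s).
\end{equation}

\emph{Step 2: the string equation.} Take $f_s=f+s$, with $\Pi$ and $a_s$ independent of $s$. The left-hand side of \eqref{variation} vanishes by Proposition \ref{twisted theory}(3). The connection $\p_s-1/t$ preserves $L_\can$, and $\sK(e,e)=1$. So \eqref{variation} becomes
\[
\sum_{k\geq0}(x_{k+1}+q_{k+1})\frac{\p\cF}{\p x_k}+\frac{x_0^2}{2}=0.
\]
For $f=\frac12\sum z_a^2$, we have $e=[1]$ and $q=-t$. This gives the string equation and $\langle\tau_0^3\rangle^I_0=1$. The dilaton equation is part of Proposition \ref{twisted theory}(1).

\emph{Step 3: quadratic functions.} If $f$ is quadratic, then $q=q_1t$. The dilaton equation reads $-q_1c_{g,(\bfk,1)}=(2g-2+n)c_{g,\bfk}$. Nondegenerate quadratic forms with a square root of the determinant form a connected manifold, because $GL_d(\C)$ acts transitively on them. Integrating \eqref{flatness} on this manifold gives
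\begin{equation}\label{quadratic}
c_{g,\bfk}(f)=(-q_1)^{2-2g-n}\langle\tau_\bfk\rangle^I_g.
\end{equation}
When $f$ is replaced by $f/\lambda$, the number $q_1$ is multiplied by $\lambda^{d/2}$. The map $R_\lambda$ sends $t^ke$ to $\lambda^{k-1+d/2}t^ke$. Comparing \eqref{quadratic} with Lemma \ref{scaling}, we find that $\langle\tau_\bfk\rangle_g^I$ vanishes unless
\[
\sum_i\Big(k_i-1+\frac d2\Big)+\frac d2(2-2g-n)=(3-d)(g-1).
\]
This says that $\sum(k_i-1)=3g-3$, and completes the proof of (1).

\emph{Step 4: general germs.} Consider the holomorphic family $f_s(z)=s^{-2}f(sz)$, which joins $f$ to its quadratic part. We have $q_l(f_s)=s^{2l-2}q_l(f)$, so only the terms with $l\geq2$ occur in \eqref{flatness}. The functions $\langle\tau_\bfk\rangle^I_g(q(f_s))$, defined as in \eqref{shifted}, solve the same system. By \eqref{quadratic}, they have the same values at $s=0$. By tameness, both solutions vanish when $\sum(k_i-1)$ exceeds a bound depending only on $g$. Descending induction on $\sum(k_i-1)$ shows that they agree. This proves (2).
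\end{proof}

\section{Collision of two critical points}\label{sec rigidity}

In this section, we show that the numbers $\langle\tau_\bfk\rangle_g^I$ are the intersection numbers on $\Mbar_{g,n}$. The main step is a statement about functions of one variable.

\subsection{A rigidity theorem for invariants of plane curves}

For a function $v(z)$ with a Morse critical point $p$, let $q_p(v)$ be the series of \S\ref{subsec SG}, formed with the volume form $dz$.

\begin{thm}\label{rigidity}
Let $g\geq2$ and $G\in\C[q_1^{\pm1},q_2,q_3,\dots]$. Assume that:
\begin{enumerate}[(1)]
\item $G$ is homogeneous of degree $2-2g$ for the grading $\deg q_l=1$, and of degree $3g-3$ for the grading $\deg q_l=l-1$;
\item for every holomorphic germ $v$ vanishing to order exactly $3$ at $0$, the function
\[
s\longmapsto\sum_{p:\,v'(p)=s}G\big(q_p(v-sz)\big)
\]
is bounded near $s=0$.
\end{enumerate}
Then $G=0$.
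\end{thm}

Note that $G$ is even, so the sign ambiguity of $q_p$ plays no role.

\begin{proof}
\emph{Step 1: $G$ defines an affine invariant.} Consider a germ of a smooth curve in the $(z,y)$-plane, at a point with horizontal tangent that is not an inflection point. Choose a parameter $\xi$ with $y=y(0)+\xi^2/2$, and write $dz=\sum_ja_j\xi^jd\xi$. The curve is the graph of a Morse function, for which
\[
q_{k+1}=-(2k-1)!!\,a_{2k}.
\]
Thus $G$ is a function of the curve germ, and finitely many $q_l$ can be prescribed arbitrarily subject to $q_1\neq0$.

The shear $z\mapsto z+\ep y$ changes only $a_1$, so it preserves $G$. The scaling $z\mapsto\lambda z$ multiplies $G$ by $\lambda^{2-2g}$. The scaling $y\mapsto\lambda y$ multiplies $q_l$ by $\lambda^{-(l-1)-1/2}$, so it also multiplies $G$ by $\lambda^{2-2g}$. Hence $G$ is invariant under the subgroup of $SL_2(\C)$ that preserves the horizontal direction.

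Given any point of a smooth curve that is not an inflection point, we make the tangent horizontal by an element of $SL_2(\C)$ and evaluate $G$. This defines a function $\widetilde G$ on the curve, and the construction is $SL_2(\C)$-invariant. On a graph $y=v(z)$,
\[
\widetilde G(p)=G\big(q_p(v-v'(p)z)\big).
\]
Writing $v_j$ for the $j$-th derivative, we see that $\widetilde G\in\C[v_2^{\pm1},v_3,v_4,\dots]$. It is homogeneous of degree $2-2g$ in $v$.

\emph{Step 2: a vanishing Euler-Lagrange expression.} Let $s=dy/dz$ be the slope, and consider the form $\widetilde G\,ds=\widetilde Gv_2\,dz$. Suppose that $v''$ has a simple zero at $z_0$. Then $z\mapsto v'(z)$ is a double cover branched at $z_0$. Apply (2) to $v$ minus its tangent line at $z_0$. It shows that the trace of $\widetilde G$ under this cover is bounded, hence holomorphic. Therefore
\[
\oint\widetilde Gv_2\,dz=0
\]
on a small circle around $z_0$. For any holomorphic $\psi$ and small $\varepsilon$, the same holds for $v+\varepsilon\psi$ on the same circle. Differentiating in $\varepsilon$ and integrating by parts, we obtain
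\[
\oint\psi\,\mathcal E\,dz=0,\qquad\mathcal E=\sum_j\Big(-\frac d{dz}\Big)^j\frac{\p(\widetilde Gv_2)}{\p v_j}\in\C[v_2^{\pm1},v_3,\dots].
\]
Since $\psi$ is arbitrary, $\mathcal E$ evaluated on $v$ is holomorphic at $z_0$.

Suppose that $\mathcal E=v_2^{-m}N$, where $m>0$ and $N$ is a polynomial not divisible by $v_2$. We can choose $v$ with $v_2=0$, $v_3\neq0$ and $N\neq0$ at $z_0$. This produces a pole, which is a contradiction. So $\mathcal E$ is a polynomial. It is homogeneous of degree $2-2g<0$ in $v$, and therefore $\mathcal E=0$.

\emph{Step 3: using the symmetry.} Consider short arcs with no inflection points and no vertical tangents. We allow holomorphic variations that fix the jets of sufficiently high order at both endpoints. Since $\mathcal E=0$, the integral $\int\widetilde G\,ds$ is stationary under all such variations.

For small $\ep$, apply this to the image of an arc under the shear $z\mapsto z+\ep y$. The function $\widetilde G$ is unchanged, and the slope becomes $s/(1+\ep s)$. Hence $\int\widetilde G\,(1+\ep s)^{-2}ds$ is stationary. Expanding in $\ep$, we conclude that
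\[
\int\widetilde G\,\phi(s)\,ds
\]
is stationary for every polynomial $\phi$.

Now parametrize the arc by its slope:
\[
z=w'(s),\qquad y=sw'(s)-w(s),\qquad w''\neq0.
\]
The Legendre transform $w$ can be varied freely. Since $v_2=1/w_2$ and $d/dz=w_2^{-1}d/ds$, the function $\widetilde G$ becomes an element $\Lambda\in\C[w_2^{\pm1},w_3,\dots]$. We vary $w$ on a segment by polynomials that vanish to high order at its ends. By Weierstrass approximation, stationarity gives
\[
\sum_j\Big(-\frac d{ds}\Big)^j\Big(\phi(s)\frac{\p\Lambda}{\p w_j}\Big)=0
\]
for all $w$ and all polynomials $\phi$. For fixed $w$, the left-hand side is a linear differential operator in $\phi$ that kills all polynomials. So all its coefficients vanish. If $\Lambda$ were nonconstant, its leading coefficient would be $\pm\p\Lambda/\p w_j$, where $w_j$ is the highest derivative occurring in $\Lambda$, and this is nonzero for some $w$. Thus $\Lambda$ is constant. Hence $G$ is constant, and $G=0$ by (1).
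\end{proof}

\subsection{Proof of the main theorem}\label{subsec proof}

\begin{prop}\label{WK}
For every admissible quantization, $\langle\tau_\bfk\rangle^I_g=\langle\tau_\bfk\rangle_g$.
\end{prop}

\begin{proof}
In genus zero, both sides are determined by the properties in Proposition \ref{Morse}(1). Let $g\geq1$, and assume the equality in all smaller genera. Put
\[
\langle\tau_\bfk\rangle'=\langle\tau_\bfk\rangle_g^I-\langle\tau_\bfk\rangle_g,
\]
and define $\langle\tau_\bfk\rangle'(q)$ by \eqref{shifted}. These differences satisfy the dimension constraint and the string and dilaton equations.

Let $v$ vanish to order exactly $3$ at $0$. On a small ball, consider the family
\[
f_s=v(z_1)-sz_1+\frac12\sum_{a\geq2}z_a^2.
\]
For small $s\neq0$, it has two Morse critical points, whose series are $q_p(v-sz)$. Choose a holomorphic family of polarizations $L_s$ over the whole disc, including $s=0$.

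By Proposition \ref{Morse}(2), for $s\neq0$ the potentials $\cF^{f_s,L_s}$ and $\cG^{f_s,L_s}$ are sums over the same graphs. They have the same edges, and the same vertices of genus less than $g$. The only stable graph of type $(g,1)$ with a vertex of genus $g$ is the graph without edges. Hence, for a holomorphic section $a$ of $H_{f_s}$,
\begin{equation}\label{difference}
\cF^{f_s,L_s}_{g,1}(a)-\cG^{f_s,L_s}_{g,1}(a)=\sum_p\sum_{k\geq0}\sigma_p(a)_k\,\langle\tau_k\rangle'(q_p),
\end{equation}
where $\sigma_p(a)_k$ is the coefficient of $t^k$. By Propositions \ref{complete} and \ref{Milanov}, the left-hand side is bounded as $s\to0$.

Suppose that $g=1$. The string and dilaton equations express all the differences as multiples of $c=\langle\tau_1\rangle'$. In particular,
\[
\langle\tau_0\rangle'(q)=c\,\frac{q_2}{q_1^2},\qquad\langle\tau_1\rangle'(q)=-\frac{c}{q_1},\qquad\langle\tau_k\rangle'(q)=0\quad(k\geq2).
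\]
So the contribution of $p$ to \eqref{difference} is $c$ times the coefficient of $t$ in $\sigma_p(a)/\sigma_p([1])$. Take $v=z^3/3$ and $a=[z_1]$. At $p=\pm\sqrt s$,
\[
\frac{\sigma_p([z_1])}{\sigma_p([1])}=p-\frac{v'''(p)}{2v''(p)^2}\,t+O(t^2)=p-\frac t{4s}+O(t^2).
\]
Thus \eqref{difference} equals $-c/(2s)$, and boundedness forces $c=0$.

Suppose that $g\geq2$. Define
\[
G(q)=\sum_{m\geq1}\frac{(-q_1)^{2-2g-m}}{m!}\sum_{l_1,\dots,l_m\geq2}\langle\tau_{l_1}\cdots\tau_{l_m}\rangle'\,q_{l_1}\cdots q_{l_m}.
\]
It satisfies condition (1) of Theorem \ref{rigidity}, and $\p G/\p q_l=\langle\tau_l\rangle'(q)$ for $l\geq1$. Take $a=[-t]$, so that $\sigma_p(a)=q_p$. By Euler's identity, \eqref{difference} equals $(2-2g)\sum_pG(q_p)$. So condition (2) holds as well, and $G=0$.

Thus the differences vanish when all $k_i\geq2$. The string and dilaton equations reduce every other difference to this case.
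\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
For Morse $f$, combine Propositions \ref{Morse} and \ref{WK}. In general, consider $f_s=f-\sum_as_az_a$ on small balls around $Z$. By Sard's theorem, it is Morse for generic $s$. Extend $L$ to a holomorphic family. Both potentials are continuous in $s$, by Propositions \ref{complete} and \ref{Milanov}. They agree for generic $s$, so they agree at $s=0$.
\end{proof}

\section{Applications to mirror symmetry}

In this section, we combine Theorem \ref{main theorem} with known descriptions of the A-model. Throughout, the Kodaira-Spencer potential is formed from any admissible quantization of the relevant dimension.

\subsection{Toric Fano manifolds}

Let $Y$ be a smooth toric Fano $d$-fold, with primitive ray generators $b_i\in\mathbb Z^d$ and toric divisors $D_i$. For $\eta=\sum\eta_iD_i\in H^2(Y,\C)$, the mirror is
\[
X=(\C^*)^d,\qquad\Omega=\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_d}{x_d},\qquad f_\eta=\sum_ie^{\eta_i}x^{b_i}.
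\]
The genus-zero mirror theorem \cite{Giv98,Iri,CCIT} gives an isomorphism
\[
\Phi_\eta:H^*(Y)[[t]]\longrightarrow H_{f_\eta},
\]
holomorphic in $\eta$. It sends $1$ to $[1]$ and the Poincar\'e pairing to $\sK$. It identifies the quantum connection with the Gauss-Manin connection, in the directions of both $\eta$ and $t$. Our $t$ is the variable $-z$ of \cite{Iri}. Put $L_\eta=\Phi_\eta(t^{-1}H^*(Y)[t^{-1}])$.

\begin{cor}\label{cor Fano}
For all $\eta$, all $\gamma_i\in H^*(Y)$, and all $n\geq1$ with $2g-2+n>0$,
\[
\cF_{g,n}^{f_\eta,L_\eta}\big(t^{k_1}\Phi_\eta\gamma_1,\dots,t^{k_n}\Phi_\eta\gamma_n\big)=\sum_\beta e^{\eta\cdot\beta}\int_{[\Mbar_{g,n}(Y,\beta)]^{\mathrm{vir}}}\prod_i\bar\psi_i^{k_i}\,\mathrm{ev}_i^*\gamma_i,
\]
where $\bar\psi_i$ is pulled back from $\Mbar_{g,n}$.
\end{cor}

\begin{proof}
Suppose first that $f_\eta$ is Morse, with distinct critical values $u_p$. The Givental-Teleman theorem \cite{Giv01,Tel} expresses the right-hand side by the formula of Definition \ref{def Givental}. The role of the $e_p$ is played by the basis $e'_p$ of $H^*(Y)[[t]]$, unique up to signs, whose leading terms are orthonormal and for which $e^{u_p/t}e'_p$ is flat in the direction of $t$. The normalized oscillatory integrals are flat, so the basis $\Phi_\eta^{-1}e_p$ has these properties by \eqref{Pham}. The right-hand side is therefore $\cG^{f_\eta,L_\eta}_{g,n}$, and Theorem \ref{main theorem} applies.

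Such $\eta$ are dense. Indeed, the $b_i$ span $\C^d$, so $f_\eta$ is generically Morse by Sard's theorem. The derivatives $\p u_p/\p\eta_i=e^{\eta_i}x^{b_i}(p)$ determine $p$, because the $b_i$ generate $\mathbb Z^d$. So the critical values are generically distinct.

Both sides are continuous in $\eta$. For the left-hand side, this is Proposition \ref{complete}. The right-hand side is a finite sum because $Y$ is Fano.
\end{proof}

\subsection{Invertible polynomials}

Let $f^T$ be an invertible quasi-homogeneous polynomial in $d$ variables with no chain variable of weight $1/2$, and let $f$ be its Berglund-H\"ubsch transpose. He, Li, Shen and Webb \cite{HLSW} construct a good basis for $f$. They prove that the associated Saito-Givental theory is isomorphic, in all genera, to the FJRW theory of $f^T$ with its maximal diagonal symmetry group. The primitive form at the origin of the deformation space is represented by a constant multiple $\Omega$ of $dz_1\wedge\cdots\wedge dz_d$. Let $L$ be the polarization defined by this good basis. Theorem \ref{main theorem} immediately gives the following result.

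\begin{cor}\label{cor FJRW}
Under the isomorphism of \cite{HLSW}, the correlators $\cF^{f,L}_{g,n}$ of $(\C^d,\Omega,f)$ equal the FJRW correlators of $f^T$, in all genera and with all descendants.
\end{cor}

\subsection{Local Calabi-Yau threefolds}

Let $x,y$ be linear coordinates on $\C^2$ or logarithmic coordinates on $(\C^*)^2$. Let $\Sigma=\{\Xi(x,y)=0\}$ be a smooth reduced curve on which $dx$ has finitely many zeros, all simple. Consider
\[
X=\{uv=\Xi(x,y)\},\qquad\Omega=\frac{du}{u}\wedge dx\wedge dy,\qquad f=x.
\]
The critical points of $f$ are given by $u=v=\Xi=\p_y\Xi=0$. They correspond to the zeros $p$ of $dx$ on $\Sigma$.

Near each $p$, choose a coordinate $\xi$ on $\Sigma$ with $x=x(p)+\xi^2/2$. Fix a fundamental differential of the second kind, and expand it near $(p,p')$ as
\[
\Big(\frac{\delta_{pp'}}{(\xi-\xi')^2}+\sum_{j,j'\geq0}\mathsf B^{pp'}_{jj'}\,\xi^j\xi'^{j'}\Big)d\xi\,d\xi'.
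\]
Put
\[
C^{pp'}_{kl}=(2k-1)!!\,(2l-1)!!\,\mathsf B^{pp'}_{2k,2l},\qquad q_p^\Sigma\sim-t\,(2\pi t)^{-1/2}\int e^{-\xi^2/2t}\,dy.
\]
Let $\check F_g$, for $g\geq2$, be the Eynard-Orantin free energies \cite{EO07}, with the conventions of \cite{FLZ}. We use two known results.
\begin{enumerate}[(a)]
\item $\check F_g$ is the sum over connected stable graphs of genus $g$ without legs, with vertices $\langle\tau_\bfk\rangle_{g_v}(q_p^\Sigma)$ and edges $C^{pp'}_{kl}$; see \cite[Theorem 3.7]{DOSS} and \cite{FLZ}.
\item Let $\Sigma$ be the generically framed mirror curve of a smooth semi-projective toric Calabi-Yau threefold $Y$, near the large radius limit. Normalize the fundamental differential on the $A$-cycles of that limit. Under the mirror map, the genus $g$ Gromov-Witten potential of $Y$ is $F_g^Y=(-1)^{g-1}\check F_g$; see \cite{EO15,FLZ}.
\end{enumerate}

\begin{cor}\label{cor threefold}
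The signs of the $\sigma_p$ can be chosen so that $q_p=\sqrt{-1}\,q_p^\Sigma$. With this choice, let $L=L_\can+\sum C^{pp'}_{kl}\,t^ke_p\otimes t^le_{p'}$. Then the free energies of Kodaira-Spencer gravity on the threefold $X$ are
\[
\cF^{f,L}_{g,0}=(-1)^{g-1}\check F_g,\qquad g\geq2.
\]
In the situation of (b), they equal $F_g^Y$.
\end{cor}

\begin{proof}
Near a critical point we have $\p_x\Xi\neq0$. Solve $\Xi(x,y)=h$ in the form
\[
x=x(0,y)+h\,m(h,y),\qquad m\neq0,
\]
and put $u'=u\,m(uv,y)$. Since $m+h\,\p_hm=1/\p_x\Xi$, the coordinates $(u',v,y)$ on $X$ satisfy
\[
f=x(0,y)+u'v,\qquad\Omega=\frac{du\wedge dv\wedge dy}{\p_x\Xi}=du'\wedge dv\wedge dy.
\]
The Hessian determinant of $u'v$ is $-1$, which proves the first assertion.

By Theorem \ref{main theorem} and the dilaton equation, $\cF^{f,L}_{g,0}$ is the graph sum in (a) with $q_p$ in place of $q^\Sigma_p$. By \eqref{shifted}, this multiplies each graph by
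\[
\prod_v(\sqrt{-1})^{2-2g_v-n_v}=(-1)^{g-1}.
\]
The last assertion now follows from (b).
\end{proof}

\begin{rem}
In dimension three, Lemma \ref{scaling} shows that the free energies do not change when $f$ is rescaled and the polarization is transported accordingly. The superpotential in Corollary \ref{cor threefold} may therefore be taken arbitrarily small.
\end{rem}

\end{document}
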